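# Admissible minimax estimation of a normal mean with completely unknown covariance matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate an $m\times p$ normal mean matrix under invariant quadratic loss. The $p\times p$ covariance matrix is unknown, $p\ge2$, and a Wishart matrix with $n$ degrees of freedom is available. We construct explicit estimators that are both admissible and minimax whenever $mp\ge3$ and $n\ge 40p$. For a mean vector, $n\ge 6p+15$ suffices and the estimator has a closed form. For $mp\ge5$ and $n$ at least a constant multiple of $p$, we obtain proper Bayes minimax estimators. We also determine, for every $n\ge p$, all admissible $GL(p)$-equivariant estimators. They are linear, so none is minimax when $mp\ge3$.

## 1. Introduction

Let $X\sim N_{m\times p}(\Theta,I_m\otimes\Sigma)$ and $S\sim W_p(n,\Sigma)$ be independent, with $n\ge p$ and with $\Theta$ and $\Sigma\succ0$ unknown. This is the canonical form of multivariate linear regression, and $m=1$ is the problem of a mean vector. The risk of an estimator $\delta$ is
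$$\mathcal R(\delta)=E\operatorname{tr}\{(\delta-\Theta)\Sigma^{-1}(\delta-\Theta)'\}.$$
The estimator $X$ is minimax, with constant risk $mp$. It is admissible when $mp\le2$.

We write $N=n+m$, $T=S+X'X$ and $\Omega=\Sigma^{-1}$. The determinant is $|\cdot|$, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ are the Frobenius inner product and norm. The letter $c$ denotes positive constants that may change from line to line.

### Previous results

For known $\Sigma$, admissible minimax estimators go back to Strawderman (1971) and Brown (1971). Tsukuma (2008) treated mean matrices.

When the covariance is known up to a scalar (our case $p=1$), Strawderman (1973) found proper Bayes minimax estimators in dimension at least five. Maruyama and Strawderman (2021, 2023) obtained admissible minimax estimators in every dimension at least three, for $n\ge2$. Their estimators are scale equivariant.

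For completely unknown $\Sigma$, many minimax estimators are known; see James and Stein (1961) and Konno (1991). Generalized Bayes minimax estimators were given by Lin and Tsai (1973) for $m=1$, and by Tsukuma (2009) and Yuasa and Kubokawa (2021) for matrices. The last paper found the closed form
$$X-k_0X\{I+(1-k_0)S^{-1}X'X\}^{-1},\qquad 0<k_0<1. \tag{1}$$
Its stated motivation is that a generalized Bayes estimator is "close to being admissible". To my knowledge, the admissibility of these generalized Bayes estimators was undecided. Although complete class theorems guarantee that admissible minimax estimators exist, I know of no explicit example with $p\ge2$ and $mp\ge3$.

### New results

Fix any matrix $\Psi\succ0$ and numbers $\alpha,\beta,r>0$. For $0<\lambda\le1$ put
$$M_\lambda=|S|^{-\alpha/2}|S+\Psi|^{-\beta/2}|S+\lambda X'X|^{-r/2},$$
$$A=\alpha S^{-1}+\beta(S+\Psi)^{-1},\qquad B=B_\lambda=r(S+\lambda X'X)^{-1}.$$
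Let $\nu$ be either the point mass at $1$ or the measure $\nu_s(d\lambda)=\lambda^{s/2-1}d\lambda$ on $(0,1)$, where $s>0$. Let $E_*$ denote the average over $\lambda$ with weight proportional to $M_\lambda\,\nu(d\lambda)$. Our estimator is
$$\delta=X-X\,E_*[\lambda B]\,(A+E_*B)^{-1}. \tag{2}$$
For the point mass it has the closed form
$$\delta=X-rX\Big[rI+\{\alpha S^{-1}+\beta(S+\Psi)^{-1}\}(S+X'X)\Big]^{-1}. \tag{3}$$

**Theorem 1.** *Let $p\ge2$. In each row below, the estimator is admissible among all estimators and has risk less than $mp$ at every $(\Theta,\Sigma)$.*

| | Dimensions | Degrees of freedom | Estimator | $(\alpha,\beta,r)$ |
|---|---|---|---|---|
| (a) | $m=1,\ p\ge3$ | $n\ge6p+15$ | (3) | $(n-2p+3.8,\ 2p-1.8,\ p-1.9)$ |
| (b) | $2\le m<5p$ | $n\ge40p$ | (2) with $\nu_s$, $s=mp-1.9$ | $(N/2-p,\ 2p,\ N/2)$ |
| (c) | $m\ge5p$ | $n\ge24p$ | (3) | $(n-2p,\ 2p,\ m+p)$ |

*Moreover, there is an absolute constant $n_0$ such that the family (2) contains a proper Bayes minimax estimator whenever $mp\ge5$ and $n\ge n_0p$.*

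Setting $\Psi=0$ in (3) gives (1) with $k_0=r/(\alpha+\beta+r)$. The next theorem shows that the symmetry broken by $\Psi$ must be broken. Call $\delta$ *equivariant* if $\delta(XG,G'SG)=\delta(X,S)G$ for all $G\in GL(p)$.

**Theorem 2.** *Let $m\ge1$ and $n\ge p\ge2$. An equivariant estimator is admissible if and only if it equals $LX$ almost everywhere, where $L$ is a constant symmetric matrix with*
$$0\preceq L\preceq I_m,\qquad p\cdot\dim\ker(I_m-L)\le2.$$
*In particular, if $mp\ge3$, no equivariant estimator is both admissible and minimax.*

Thus (1) is inadmissible for every $p\ge2$, as is every other nonlinear equivariant generalized Bayes estimator. The equivariant solution for $p=1$ has no counterpart for $p\ge2$.

Theorem 2 holds for all $n\ge p$. Theorem 1 leaves open the explicit construction for smaller values of $n/p$, and its constants are not optimized.

Two ideas come from earlier work. Priors whose marginals are products of powers of determinants were used in testing by Kiefer and Schwartz (1965). Comparing $GL(p)$ with a triangular subgroup is the device that James and Stein (1961) used for estimating $\Sigma$.

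## 2. The prior

With respect to $d\mu=|S|^{(n-p-1)/2}dX\,dS$, the data have density
$$c\,|\Omega|^{N/2}\exp\{\langle\Theta\Omega,X\rangle-\tfrac12\langle\Omega,T\rangle-\tfrac12\operatorname{tr}\Theta\Omega\Theta'\}.$$
In the coordinates $(X,T)$, the sample space is the open convex set $\mathcal X=\{T\succ X'X\}$.

Suppose that the marginal density $M$ of a prior $\pi$ is finite on $\mathcal X$. It is a Laplace transform, so we may differentiate under the integral. The posterior mean of $\Omega$ and the generalized Bayes estimator are
$$\widehat\Omega=-2\nabla_T\log M,\qquad \delta_\pi=(\nabla_X\log M)\,\widehat\Omega^{-1}. \tag{4}$$
If $\pi$ is finite, completing the square gives, for any estimator $d$,
$$\int\{\mathcal R(d)-\mathcal R(\delta_\pi)\}\,d\pi=\int\operatorname{tr}\{(d-\delta_\pi)\widehat\Omega(d-\delta_\pi)'\}\,M\,d\mu. \tag{5}$$

Take $M=\int M_\lambda\,d\nu$. Since $S=T-X'X$ and $S+\lambda X'X=T-(1-\lambda)X'X$, formula (4) gives $\widehat\Omega=A+E_*B$ and the estimator (2).

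**Lemma 3.** *Suppose that*
$$\alpha>p-1,\quad r>m+p-1,\quad \alpha+r<N-p+1,\quad \alpha+\beta+r>N+p-1. \tag{A}$$
*Then $M_\lambda$ is the marginal density of a finite prior $\pi_\lambda$ of total mass $c\lambda^{-mp/2}$.*

*Proof.* Let $\Omega=\Omega_1+\Omega_2+\Omega_3$. Give the positive definite matrices $\Omega_i$ the joint density
$$c\,\lambda^{-mp/2}|\Omega|^{-n/2}|\Omega_1|^{(\alpha-p-1)/2}|\Omega_2|^{(\beta-p-1)/2}|\Omega_3|^{(r-m-p-1)/2}e^{-\langle\Psi,\Omega_2\rangle/2}.$$
Given these matrices, let $\Theta\sim N\big(0,I_m\otimes\{(\lambda\Omega_3)^{-1}-\Omega^{-1}\}\big)$. After $\Theta$ is integrated out, $X\sim N(0,I_m\otimes(\lambda\Omega_3)^{-1})$. The remaining integral is a product of three Wishart integrals. They converge because $\alpha,\beta,r>p-1$, and their product is $M_\lambda$ for a suitable $c$.

The mass of $\pi_\lambda$ is $\int M_\lambda\,d\mu$. Substituting $X=\lambda^{-1/2}ZS^{1/2}$ turns it into
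$$\lambda^{-mp/2}\int|I+Z'Z|^{-r/2}dZ\ \int|S|^{(N-\alpha-r-p-1)/2}|S+\Psi|^{-\beta/2}dS.$$
The first factor is a matrix $t$ integral, finite for $r>m+p-1$. The second is a matrix beta integral of the second kind, finite when $N-\alpha-r>p-1$ and $\beta-(N-\alpha-r)>p-1$. For both integrals see Gupta and Nagar (2000, Chapters 4 and 5). ∎

Condition (A) implies $n>3p-3$, and hence $n\ge p+2$ when $p\ge2$.

## 3. A bound for the risk

Write (2) as $\delta=X+g$, and set
$$\bar B=E_*B,\quad \Phi=E_*[\lambda B],\quad w=E_*\lambda,\quad C=(A+\bar B)^{-1},$$
$$y=g+\lambda X,\qquad v=gA+yB.$$
Then $g=-X\Phi C$, which is equivalent to $E_*v=0$. Expanding $yBy'$ and using $X\Phi=-g(A+\bar B)$ gives
$$E_*[yBy']=E_*[\lambda^2XBX']-g(2A+\bar B)g'. \tag{6}$$

The change $(X,S,\Psi)\mapsto(XG,G'SG,G'\Psi G)$ sends $g$ to $gG$ and leaves $E_*$ unchanged. At a given sample point we can therefore use *standard coordinates*, in which $S=I$ and $X'X=\operatorname{diag}(f_1,\dots,f_p)$. All our bounds will be uniform in $\Psi$. In standard coordinates, put
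$$q_i=\frac{\lambda f_i}{1+\lambda f_i},\qquad k=\sum_iq_i.$$
Then
$$\alpha I\preceq A\preceq(\alpha+\beta)I,\qquad B=r\operatorname{diag}(1-q_i),\qquad \lambda\operatorname{tr}XBX'=rk.$$
Also $\|\lambda XB\|^2=r^2\lambda\sum_i q_i(1-q_i)\le r^2p\lambda$. Since $v=yB-E_*[yB]$, it follows that in standard coordinates
$$\|g\|^2\le cw,\qquad E_*\|v\|^2\le cw, \tag{7}$$
with $c$ independent of the sample point.

**Lemma 4.** *Let $n\ge p+2$. Then $\mathcal R(\delta)-mp=E\widehat\Delta$ for a bounded statistic $\widehat\Delta$. In standard coordinates,*
$$\begin{aligned}\widehat\Delta\le{}&(n+p+1-2\operatorname{tr}\bar BC)\|g\|^2+\frac2rE_*\big[\operatorname{tr}(yBy')\operatorname{tr}(BC)+\operatorname{tr}(yBCBy')\big]\\&+2E_*\operatorname{tr}(vCv')-2m\operatorname{tr}(\Phi C).\end{aligned} \tag{8}$$

*Proof.* We first derive a convenient form of the Stein and Stein–Haff identities. Write $S=Y'Y$, where $Y\sim N_{n\times p}(0,I_n\otimes\Sigma)$. Then
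$$\mathcal R(\delta)-mp=E\big[\langle2g,(X-\Theta)\Omega\rangle+\langle YS^{-1}g'g,Y\Omega\rangle\big].$$
Gaussian integration by parts, justified below, turns this into $E\widehat\Delta$. Here $\widehat\Delta$ is the divergence in $(X,Y)$ of the field $(2g,\,YS^{-1}g'g)$.

For $H\in\mathbb R^{m\times p}$, let $J(H)$ be the derivative of $g$ in the direction $dX=H$, $dS=g'H+H'g$. We claim that
$$\widehat\Delta=(n-p-1)\operatorname{tr}(gS^{-1}g')+2\operatorname{tr}J. \tag{9}$$
The first term comes from differentiating the factor $YS^{-1}$. By cyclicity of the trace, differentiating $g'g$ contributes twice the trace of the map $dS\mapsto d(g'g)$. By cyclicity again, this is twice the trace of the part of $J$ due to $dS$. The part due to $dX$ gives the divergence of $2g$. This proves (9).

Put $A_1=\alpha S^{-1}$, $A_2=\beta(S+\Psi)^{-1}$, $\alpha_1=\alpha$ and $\alpha_2=\beta$. In the direction above,
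$$dA_i=-\alpha_i^{-1}A_i(g'H+H'g)A_i,\qquad dB=-r^{-1}B(y'H+H'y)B.$$
Also $d\log M_\lambda=-\langle v,H\rangle$ plus a term that does not depend on $\lambda$. Differentiating $E_*v=0$ therefore gives
$$J(H)=\Big\{\sum_{i}\alpha_i^{-1}gA_i(g'H+H'g)A_i+r^{-1}E_*[yB(y'H+H'y)B]+E_*[v\langle v,H\rangle]-H\Phi\Big\}C.$$
A map $H\mapsto F_1HF_2$ has trace $\operatorname{tr}F_1\operatorname{tr}F_2$, and a map $H\mapsto F_1H'F_2$ has trace $\langle F_1,F_2\rangle$. Hence
$$\begin{aligned}\operatorname{tr}J={}&\sum_i\alpha_i^{-1}\big[\operatorname{tr}(gA_ig')\operatorname{tr}(A_iC)+\operatorname{tr}(gA_iCA_ig')\big]\\&+r^{-1}E_*\big[\operatorname{tr}(yBy')\operatorname{tr}(BC)+\operatorname{tr}(yBCBy')\big]\\&+E_*\operatorname{tr}(vCv')-m\operatorname{tr}(\Phi C).\end{aligned}$$

Each term is unchanged on passing to standard coordinates, where it is bounded by (6) and (7). In these coordinates $A_1$ and $A_2$ commute, $A_i\preceq\alpha_iI$, and $C\preceq A^{-1}$. Thus $\sum_i\alpha_i^{-1}A_iCA_i\preceq I$, and the first line is at most
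$$(\operatorname{tr}AC+1)\|g\|^2=(p+1-\operatorname{tr}\bar BC)\|g\|^2.$$
This proves (8).

It remains to justify the integration by parts. The field is smooth where $Y$ has full rank. It has bounded divergence, and its norm is at most $c\|Y\|$ by (7). Cut it off where the least singular value $\sigma$ of $Y$ is below $\varepsilon$. The derivative of the cutoff contributes at most $cE[\|Y\|\sigma^{-1};\,\sigma\le2\varepsilon]$. This tends to zero because $E\operatorname{tr}S^{-1}<\infty$ for $n\ge p+2$. ∎

## 4. Admissibility

**Proposition 5.** *Assume (A). The estimator (2) is proper Bayes and admissible if $\nu$ is the point mass, or if $\nu=\nu_s$ with $s>mp$. It is admissible for every $\nu_s$ with $s>mp-2$.*

*Proof.* In the first two cases, $\int\pi_\lambda\,d\nu$ is finite by Lemma 3. By (5), $\delta$ is its unique Bayes estimator, so it is admissible.

For $s>mp-2$ we use the method of Blyth (1951). The risk of $\delta$ is bounded, by (7). Let $\delta_\varepsilon$ be the Bayes estimator for the finite prior $\pi^\varepsilon=\int_\varepsilon^1\pi_\lambda\,d\nu_s$. Its posterior mean of $\Omega$ is $\widehat\Omega_\varepsilon=A+E_*[B\mid\lambda>\varepsilon]\succeq\alpha S^{-1}$, and
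$$(\delta-\delta_\varepsilon)\widehat\Omega_\varepsilon=E_*[v\mid\lambda>\varepsilon].$$
By (5),
$$\int\{\mathcal R(\delta)-\mathcal R(\delta_\varepsilon)\}\,d\pi^\varepsilon\le\frac1\alpha\int\big\|E_*[v\mid\lambda>\varepsilon]\,S^{1/2}\big\|^2\,P_*(\lambda>\varepsilon)\,M\,d\mu. \tag{10}$$
The integrand tends to zero as $\varepsilon\to0$, because $E_*v=0$. By Jensen's inequality and (7), it is at most $cwM$. By Lemma 3,
$$\int wM\,d\mu=c\int_0^1\lambda^{(s-mp)/2}d\lambda<\infty.$$
So (10) tends to zero by dominated convergence.

Suppose that $d$ dominates $\delta$. All the sampling distributions are equivalent, so by strict convexity $\bar d=(d+\delta)/2$ has strictly smaller risk than $\delta$ everywhere. For $\varepsilon\le1/2$, the left side of (10) is then at least $\int\{\mathcal R(\delta)-\mathcal R(\bar d)\}\,d\pi^{1/2}>0$. This is a contradiction. ∎

## 5. Minimaxity

We use standard coordinates throughout this section, and assume $X\ne0$.

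**Proposition 6.** *Let $n\ge p+2$. The estimator (3) has risk less than $mp$ everywhere if either*
$$m>p\quad\text{and}\quad r(n+p+1)<2\alpha(m-p-1), \tag{11}$$
*or*
$$p>m\quad\text{and}\quad r(n+p+1)+2(\alpha+\beta)<\frac{2(p-m)(\alpha+r)^2}{\alpha+\beta+r}. \tag{12}$$

*Proof.* Here $\lambda=1$ and $v=0$. Put $t=\operatorname{tr}BC>0$.

Suppose that $m>p$. By (6), $yBy'\preceq XBX'\preceq rI$. Therefore $\operatorname{tr}yBy'\le rk\le rp$ and $\operatorname{tr}yBCBy'\le rt$. Since $BX'XB\preceq rB$ and $C^2\preceq C/\alpha$, we also have $\|g\|^2\le rt/\alpha$. Now (8) gives
$$\widehat\Delta\le t\{(n+p+1)r/\alpha-2(m-p-1)\}<0.$$

Suppose that $p>m$. At most $m$ of the $q_i$ are nonzero, so
$$\alpha^2\|g\|^2\le\|XB\|^2=r^2\sum_iq_i(1-q_i)\le r^2(m-k).$$
Together with (6), this gives
$$m-r^{-1}\operatorname{tr}yBy'\ge(\alpha^2/r^2+2\alpha/r)\|g\|^2.$$
Since $yB=-gA$, we have $\operatorname{tr}yBCBy'\le\operatorname{tr}gAg'\le(\alpha+\beta)\|g\|^2$. Thus (8) gives
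$$\widehat\Delta\le\|g\|^2\{n+p+1+2(\alpha+\beta)/r-2t(\alpha+r)^2/r^2\}.$$
Finally $t\ge r(p-m)/(\alpha+\beta+r)$, so (12) implies $\widehat\Delta<0$. ∎

Neither condition can hold when $m=p$. The mixture over $\lambda$ covers the cases where $m$ and $p$ are comparable.

**Proposition 7.** *Let $p\ge2$, $n\ge6p$, $(\alpha,\beta,r)=(N/2-p,\,2p,\,N/2)$ and $\nu=\nu_s$. Put*
$$a=N-p-\min(s,N/2),\qquad\theta=(N+p)/a.$$
*The estimator (2) has risk less than $mp$ everywhere if*
$$\frac{nN}{(N-2p)^2}\,s+4\theta+\frac{4(s+2)}N\{m+(p+1)\theta\}<2mp. \tag{13}$$

*Proof.* **Moments of $\lambda$.** Under $E_*$, the variable $u=\log\lambda$ has density proportional to $e^{-V}$ on $(-\infty,0)$. With dots denoting derivatives in $u$,
$$\dot V=\frac{rk-s}2,\qquad \ddot V=\frac r2\sum_iq_i(1-q_i)>0.$$
Integrating the derivatives of $e^{-V}$ and $e^{u-V}$ gives
$$rE_*k\le s,\qquad rE_*[\lambda k]\le(s+2)w. \tag{14}$$

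Let $P=rI-\bar B=r\operatorname{diag}(E_*q_i)$. Then $\operatorname{tr}P\le s$ and $0\preceq P\preceq\min(r,s)I$. We have
$$A+\bar B=NI-P+Z,\qquad\text{where } -pI\preceq Z:=A_2-pI\preceq pI.$$
In particular $aI\preceq A+\bar B\preceq(N+p)I$. From (14),
$$\operatorname{tr}\Phi C\ge\frac{(rp-s-2)w}{N+p}. \tag{15}$$

**The size of $g$.** Since $\lambda$ is increasing and $1-q_i$ is decreasing in $\lambda$, Chebyshev's association inequality gives $\Phi_{ii}\le w(r-P_{ii})$. Also $X'X\Phi=P$. With $D=(NI-P)^{-1}$, we get
$$\|X\Phi D\|^2\le w\sum_i\frac{P_{ii}(r-P_{ii})}{(N-P_{ii})^2}\le\frac{rsw}{N^2}.$$
The last step uses $(r-x)/(N-x)^2\le r/N^2$, which holds because $N=2r$. Now $C=D(I+ZD)^{-1}$, and $ZD$ has operator norm at most $2p/N$. Therefore
$$\|g\|^2\le\frac{rsw}{(N-2p)^2}. \tag{16}$$

**The variance term.** The inequality of Brascamp and Lieb (1976) states that $\operatorname{Var}\phi\le E[\dot\phi^2/\ddot V]$ for a density proportional to $e^{-V}$ on an interval with $\ddot V>0$.

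Let $v_i,x_i,g_i$ be the $i$th columns of $v,X,g$. Then
$$\dot v_i=r(1-q_i)\{\lambda(1-q_i)x_i-q_ig_i\}.$$
Since $\|\lambda(1-q_i)x_i\|^2=\lambda q_i(1-q_i)$, the Cauchy–Schwarz inequality gives
$$\|\dot v_i\|^2\le r^2q_i(1-q_i)^2(\lambda+\|g_i\|^2).$$
Hence $\|\dot v\|^2\le2r\ddot V(\lambda+\|g\|^2)$. Applying the Brascamp–Lieb inequality to each entry of $v$ yields
$$2E_*\operatorname{tr}(vCv')\le\frac{4r}a(w+\|g\|^2). \tag{17}$$

**The terms in $y$.** We have $\operatorname{tr}BC\le rp/a$, $BCB\preceq(r/a)B$ and $2A+\bar B\succeq(\alpha+a)I$. By (6) and (14), the second term of (8) is at most
$$\frac{2(p+1)}a\big\{(s+2)w-(\alpha+a)\|g\|^2\big\}. \tag{18}$$

**Conclusion.** Insert (15), (17) and (18) into (8). Since $p\ge2$ and $N\ge6p$, we have $4r\le2(p+1)\alpha$. The total coefficient of $\|g\|^2$ is therefore at most $n-p$. Now use (16) and $(n-p)(N+p)\le nN$. We find that $(N+p)\widehat\Delta/(rw)$ is at most the left side of (13) minus $2mp$, which is negative. ∎

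## 6. Proof of Theorem 1

**Row (a).** For $m=1$ we have $|S+\lambda X'X|=|S|(1+\lambda W)$, where $W=XS^{-1}X'$. Moreover,
$$\int_0^1(1+\lambda W)^{-(r+2)/2}\lambda^{r/2-1}d\lambda=\frac2r(1+W)^{-r/2}.$$
By (4), the estimator (3) thus coincides with (2) for the parameters $(\alpha-2,\beta,r+2)$ and the measure $\nu_r$. These parameters satisfy (A), and $r>p-2$. Proposition 5 gives admissibility.

To check (12), put $d=\alpha+\beta+r=n+p+0.1$ and $e=\alpha+r=n-p+1.9$. The left side of (12) equals $(r+2)d-1.1r$. So it suffices to show that
$$2(p-1)e^2\ge(p+0.1)d^2.$$
The ratio $e/d$ increases with $n$. At $n=6p+15$, the difference between the two sides is
$$p^3+71.7p^2-15.93p-594.021.$$
This is positive at $p=3$ and increasing for $p\ge3$.

**Row (b).** Condition (A) holds and $s>mp-2$, so the estimator is admissible.

Put $\eta=m/N$. The assumptions $n\ge40p$, $p\ge2$ and $m<5p$ give
$$\frac{nN}{(N-2p)^2}\le1.109-\eta,\qquad\frac{4(p+1)}N\le0.15,\qquad\eta\le\min\Big(\frac19,\frac{mp}{160}\Big).$$
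They also give $\theta\le41/19$ always, and $\theta\le82/(78-s)$ when $s<78$. Since $2mp=2s+3.8$, condition (13) follows from
$$s(0.891-3\eta-0.15\theta)>4.3\theta+8\eta-3.8.$$
The table verifies this inequality. The value $mp=5$ does not occur, since $m,p\ge2$.

| $mp$ | $\eta\le$ | $\theta\le$ | left side $\ge$ | right side $\le$ |
|---|---|---|---|---|
| 4 | 1/40 | 1.09 | 1.37 | 1.09 |
| 6 to 10 | 1/16 | 1.18 | 2.15 | 1.78 |
| 11 to 20 | 1/9 | 1.37 | 3.20 | 2.99 |
| 21 to 30 | 1/9 | 1.65 | 5.92 | 4.19 |
| 31 or more | 1/9 | 2.16 | 6.79 | 6.38 |

**Row (c).** Condition (A) holds, so the estimator is proper Bayes and admissible. Condition (11) holds because
$$\frac{m+p}{m-p-1}\le\frac{6p}{4p-1}\le\frac{12}7,\qquad\frac{n+p+1}{n-2p}\le\frac{25.5}{22}<\frac76.$$

**Proper priors.** Row (c) covers $m\ge5p$. For $m<5p$ and $mp\ge5$, take the parameters of Proposition 7 with $s=mp+\frac12$, and let $n\ge n_0p$ with $n_0\ge40$. The estimator is proper Bayes by Proposition 5.

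With absolute implied constants, we have $(m+p)/N=O(1/n_0)$, $\theta\le41/19$, and
$$\theta-1\le\frac{2p+s}{N/2-p}=O\Big(\frac{1+s}{n_0}\Big).$$
The left side of (13) is therefore at most $(s+4)\{1+O(1/n_0)\}$. Since $s+4\le1.9\,mp$, condition (13) holds once $n_0$ is a sufficiently large absolute constant. ∎

## 7. Proof of Theorem 2

Let $\delta$ be equivariant and admissible. We use the coordinates $(X,T)\in\mathcal X$ and the two groups
$$\mathcal H_0=GL(p),\qquad\mathcal H_1=\{G\in GL(p):Ge_1\in\mathbb Re_1\}.$$
We show that $\delta$ is a limit of best equivariant estimators for each group. The two limits are compatible only if $\delta$ is linear.

Let $\mathcal H$ be either group, and let $\mathfrak h$ be its linear span. Both groups act transitively on covariance matrices. To compare $\mathcal H$-equivariant estimators, it therefore suffices to take $\Sigma=I$. We then write the risk as $\mathcal R(\Theta,d)$.

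### Step 1. Best equivariant estimators

Write $T=R'R$, where $R$ is the upper triangular Cholesky factor multiplied on the left by an independent uniform element of $\mathcal H\cap O(p)$. Put $U=XR^{-1}$. Every $\mathcal H$-equivariant estimator satisfies $d(X,T)=d(U,I)R$.

When $\Theta=0$, $U$ and $R$ are independent, and the law of $R$ follows from Bartlett's decomposition of $T\sim W_p(N,I)$. Multiplying by the likelihood ratio, we obtain the density of $(U,R)$ on $\{U'U\prec I\}\times\mathfrak h$:
$$c\,|I-U'U|^{(n-p-1)/2}\,\chi(R)\exp\{\langle\Theta,UR\rangle-\tfrac12\|R\|^2-\tfrac12\|\Theta\|^2\}.$$
Here $\chi(R)=\lvert\det R\rvert^{N-p}$ for $\mathcal H_0$, and $\chi(R)=\lvert\det R\rvert^{N-p}|R_{11}|^{p-1}$ for $\mathcal H_1$. In these two formulas and in (19), the bars denote absolute values.

For a finitely supported measure $\pi$ on $\Theta$, define
$$M(X,T)=\iint\chi(R)\exp\{\langle\Theta R',X\rangle-\tfrac12\langle RR',T\rangle-\tfrac12\|\Theta\|^2\}\,dR\,\pi(d\Theta).$$
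This function is finite, smooth and log-convex on $\mathcal X$. For $G\in\mathcal H$, the substitution $R\mapsto GR$ gives
$$\frac{M(XG,G'TG)}{M(X,T)}=\begin{cases}\lvert\det G\rvert^{-N},&\mathcal H=\mathcal H_0,\\ \lvert\det G\rvert^{-(N-1)}|G_{11}|^{-p},&\mathcal H=\mathcal H_1.\end{cases} \tag{19}$$
The two Jacobians are $\lvert\det G\rvert^p$ and $|G_{11}|\lvert\det G\rvert^{p-1}$.

Define $\widehat\Omega$ and $\delta_\pi$ from $M$ by (4). By (19), $\delta_\pi$ is $\mathcal H$-equivariant. With $\Theta$ drawn from the normalized measure $\pi$,
$$\widehat\Omega(U,I)=E[RR'\mid U],\qquad\delta_\pi(U,I)=E[\Theta R'\mid U]\,E[RR'\mid U]^{-1}.$$
So $\delta_\pi(U,I)$ minimizes $E[\|bR-\Theta\|^2\mid U]$ over matrices $b$. The excess at another $b$ is $\operatorname{tr}(b-\delta_\pi)\widehat\Omega(b-\delta_\pi)'$.

### Step 2. Approximation

We prove the version of Stein's (1955) necessary condition that we need. Since $\delta$ is admissible, its risk is finite at some $\Theta_0$. The $\mathcal H$-equivariant estimators with finite risk at $\Theta_0$ form a closed subspace of $L^2(P_{\Theta_0,I})$.

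Fix $\varepsilon>0$. In this subspace consider the constraints
$$\mathcal R(\Theta_0,d)\le\mathcal R(\Theta_0,\delta)-\varepsilon,\qquad\mathcal R(\Theta,d)\le\mathcal R(\Theta,\delta)+\eta,$$
for all $\eta>0$ and all $\Theta$ at which $\delta$ has finite risk. Each defines a convex set, which is closed by Fatou's lemma. The first set is bounded, hence weakly compact. By admissibility, the intersection of all the sets is empty. So the constraints are already inconsistent for finitely many $\Theta_1,\dots,\Theta_l$ and one $\eta>0$.

The vectors lying coordinatewise above some finite vector $(\mathcal R(\Theta_i,d)-\mathcal R(\Theta_i,\delta))_{i=0}^l$ form a convex set. This set contains $0$ and omits $(-\varepsilon,\eta,\dots,\eta)$. A separating hyperplane has nonnegative weights, and the weight of $\Theta_0$ is positive because the set contains $0$. Normalizing this weight to one gives a finitely supported $\pi$ with $\pi(\{\Theta_0\})\ge1$ and
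$$\int\{\mathcal R(\Theta,\delta)-\mathcal R(\Theta,d)\}\,d\pi\le\varepsilon$$
for all $\mathcal H$-equivariant $d$ with finite risk at $\Theta_0,\dots,\Theta_l$.

Apply this with $d=\delta_\pi$ on the invariant set $\{\operatorname{tr}(\delta-\delta_\pi)T^{-1}(\delta-\delta_\pi)'\le K\}$ and $d=\delta$ elsewhere. Then let $K\to\infty$. By Step 1, the function
$$h=M\operatorname{tr}\{(\delta-\delta_\pi)\widehat\Omega(\delta-\delta_\pi)'\}$$
satisfies $\int h(U,I)\,|I-U'U|^{(n-p-1)/2}dU\le c\varepsilon$.

Take $\varepsilon=2^{-j}$, and denote the resulting objects by $M_j,\widehat\Omega_j,\delta_j,h_j$. Summability and (19) give $h_j\to0$ almost everywhere on $\mathcal X$. The atom at $\Theta_0$ bounds $M_j$ below by a fixed positive continuous function. It also bounds $M_j\widehat\Omega_j$ below by a fixed positive definite matrix function. Hence $\delta_j\to\delta$ almost everywhere.

Put $Q_j=T-\delta_j'X$ and $Q=T-\delta'X$. Differentiating (19) at $G=I$ gives, for all $F\in\mathfrak h$,
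$$\operatorname{tr}(\widehat\Omega_jQ_jF)=\begin{cases}N\operatorname{tr}F,&\mathcal H=\mathcal H_0,\\(N-1)\operatorname{tr}F+pF_{11},&\mathcal H=\mathcal H_1.\end{cases} \tag{20}$$

### Step 3. The matrix $Q$ is positive definite almost everywhere

Use the sequence for $\mathcal H_0$. By (20), $Q_j=N\widehat\Omega_j^{-1}$. Thus $Q$ is symmetric and positive semidefinite almost everywhere.

Suppose that $Qz=0$ at some sample point, with $\|z\|=1$. Then $Q_jz=(\delta-\delta_j)'Xz$, and so
$$\frac N{\operatorname{tr}\widehat\Omega_j}\le z'Q_jz=\frac1N(Q_jz)'\widehat\Omega_j(Q_jz)\le\frac{\|X\|^2h_j}{NM_j}.$$
Therefore $M_j^{-1}\operatorname{tr}\widehat\Omega_j\to\infty$ almost everywhere on the set where $Q$ is singular.

On the other hand,
$$M_j^{-1}\operatorname{tr}\widehat\Omega_j=2\,\frac{d}{d\tau}\Big|_{\tau=0}\frac1{M_j(X,T+\tau I)}.$$
The functions $1/M_j$ are uniformly bounded on any closed ball in $\mathcal X$. Integrating along lines in the direction $(0,I)$ shows that the integrals of $M_j^{-1}\operatorname{tr}\widehat\Omega_j$ over the ball are uniformly bounded. By Fatou's lemma, the set where $Q$ is singular is null.

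### Step 4. Comparing the two groups

Almost everywhere,
$$\widehat\Omega_j\longrightarrow\begin{cases}NQ^{-1},&\mathcal H=\mathcal H_0,\\(N-1)Q^{-1}+p\,e_1e_1'/Q_{11},&\mathcal H=\mathcal H_1.\end{cases} \tag{21}$$
The first limit is immediate. The second matrix solves (20) with $Q$ in place of $Q_j$, because $Fe_1=F_{11}e_1$. Since $Q_j\to Q$, it suffices to show that this limiting linear system has only one symmetric solution.

Write $Q=R'R$ with $R$ upper triangular. Suppose that $W$ is symmetric and $\operatorname{tr}(WQF)=0$ for all $F\in\mathfrak h$. Taking $F=R^{-1}F_0R$ gives $\operatorname{tr}(RWR'F_0)=0$ for every upper triangular $F_0$. Hence $W=0$, and (21) follows.

We now use an elementary fact. If the gradients of smooth convex functions converge almost everywhere on an open convex set, then the limit is almost everywhere the gradient of a locally Lipschitz function. To see this, surround any point by a simplex whose vertices are points of convergence. Monotonicity of the gradients bounds them uniformly near the point, and the Arzelà–Ascoli theorem and dominated convergence apply.

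The gradient of the convex function $\log M_j$ is $(\delta_j\widehat\Omega_j,-\widehat\Omega_j/2)$. Apply the fact to both sequences in (21), and take the linear combination that eliminates $Q^{-1}$. We obtain a locally Lipschitz function $\psi$ on $\mathcal X$ such that, almost everywhere,
$$\nabla_X\psi=\frac{\delta e_1e_1'}{Q_{11}},\qquad\nabla_T\psi=-\frac{e_1e_1'}{2Q_{11}}.$$

Only the derivatives in $x=Xe_1$ and $t=T_{11}$ can be nonzero. The fibres of $(X,T)\mapsto(x,t)$ in $\mathcal X$ are convex, so $\psi$ depends only on $(x,t)$. The same is then true, almost everywhere, of $\delta e_1=-\nabla_x\psi/(2\partial_t\psi)$. Since $t=S_{11}+\|x\|^2$, there is a measurable function $\phi$ with
$$\delta e_1=\phi(Xe_1,S_{11})\quad\text{almost everywhere.}$$

### Step 5. Linearity

By equivariance, $\delta e=\phi(Xe,e'Se)$ almost everywhere, for each $e\ne0$. Since $p\ge2$, we may take $e=e_1$, $e_2$ and $e_1+e_2$. This gives
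$$\phi(x_1+x_2,\sigma_3)=\phi(x_1,\sigma_1)+\phi(x_2,\sigma_2)$$
for almost all $x_1,x_2\in\mathbb R^m$ and $\sigma_i>0$ with $|\sigma_3-\sigma_1-\sigma_2|<2\sqrt{\sigma_1\sigma_2}$.

The right side does not involve $\sigma_3$. Any compact interval of positive values of $\sigma_3$ is allowed for a nonempty open set of $(\sigma_1,\sigma_2)$. By Fubini's theorem, $\phi$ is therefore almost everywhere independent of its second argument. It is then a measurable, almost everywhere solution of Cauchy's equation, so it is linear almost everywhere. Thus $\delta=LX$ for a constant matrix $L$.

### Step 6. The admissible linear estimators

The risk of $LX$ is
$$p\operatorname{tr}L'L+\operatorname{tr}\{(I-L)'(I-L)\Theta\Omega\Theta'\}.$$
Replacing $L$ by $I-\{(I-L)'(I-L)\}^{1/2}$ preserves the second term. It strictly lowers the first term unless $I-L$ is symmetric and positive semidefinite. Replacing a negative eigenvalue of a symmetric $L$ by zero also lowers the risk. So admissibility forces $0\preceq L\preceq I$.

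Let $\ell=\dim\ker(I-L)$, and suppose that $\ell p\ge3$. After a rotation of the rows, an $\ell\times p$ block $X_1$ is left unshrunk. Replace it by
$$X_1-\frac{bX_1}{1+W},\qquad W=\operatorname{tr}X_1S^{-1}X_1'.$$
By equivariance we may take $\Sigma=I$. Let $l_-$ and $l_+$ be the least and greatest eigenvalues of $S$. Stein's identity bounds the change in risk by
$$E\,\frac{b^2l_+-2b(\ell p-2)}{1+W}\le E\frac1{1+\|X_1\|^2}\cdot E\big[b^2l_+\max(1,l_+)-2b(\ell p-2)\min(1,l_-)\big].$$
For small $b>0$, this is negative at every $\Theta$. Hence admissibility forces $\ell p\le2$.

For the converse, we use the theorem of Cohen (1966): with identity covariance, a linear estimator is admissible if its matrix is symmetric with eigenvalues in $[0,1]$, at most two of which equal $1$. So if $0\preceq L\preceq I$ and $\ell p\le2$, then $LX$ is admissible when $\Sigma=I$ is known. If $d(X,S)$ dominated $LX$ in our model, then averaging $(d+LX)/2$ over $S\sim W_p(n,I)$ would strictly improve on $LX$ at $\Sigma=I$. This is impossible.

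Finally, $LX$ has bounded risk only when $L=I$, which is excluded when $mp\ge3$. This proves the last assertion of the theorem. ∎
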